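\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\X}{\mathbf X}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathsf K}
\newcommand{\U}{\mathsf U}
\newcommand{\Y}{\mathsf Y}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\nn}[1]{[\![#1]\!]}

\begin{document}
\title[Hartree-type Dirac equation with small charge]{Global existence and scattering for the Hartree-type Dirac equation with small charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the massive Dirac equation on $\R^{1+3}$ with a Hartree-type nonlinearity given by the Yukawa potential. Scattering is known for data which are small in $H^s$, $s>0$, or small in $L^2$ with some angular regularity. We prove that smallness of the charge alone suffices. Every small $L^2$ datum has a global solution which scatters in $L^2$. For data of small charge, the problem is globally well-posed, with scattering, in each $H^s$, $s>0$, whatever the size of the $H^s$ norm. The interaction responsible for a logarithmic loss at the critical regularity is treated non-perturbatively, using the conserved current.
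\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the long time behaviour of solutions $\psi:\R^{1+3}\to\mathbb C^4$ of
\begin{equation}\label{main}
-i\gamma^\mu\partial_\mu\psi+\psi=\big(V_b*(\psi^\dagger\gamma^0\psi)\big)\psi,\qquad \psi(0)=\psi_0,\qquad V_b(x)=\frac{e^{-b|x|}}{4\pi|x|},
\end{equation}
where $b>0$ and the mass has been scaled to $1$. The matrices $\alpha^j=\gamma^0\gamma^j$ and $\beta=\gamma^0$ are Hermitian, anticommute, and square to the identity. Put $\Pi_\pm(\xi)=\frac12(I\pm\jb\xi^{-1}(\alpha\cdot\xi+\beta))$ and $\psi_\pm=\Pi_\pm\psi$. Then \eqref{main} reads
\[
L_\pm\psi_\pm=i\Pi_\pm(\phi\beta\psi),\qquad L_\pm=\partial_t\pm i\jb\nabla,\qquad \phi=V_b*(\psi^\dagger\beta\psi).
\]
A solution \emph{scatters} in $H^s$ if the two functions $e^{\pm it\jb\nabla}\psi_\pm(t)$ converge in $H^s$, both as $t\to+\infty$ and as $t\to-\infty$. The densities $\varrho=\psi^\dagger\beta\psi$, $J^0=|\psi|^2$ and $J=(J^1,J^2,J^3)=\psi^\dagger\alpha\psi$ satisfy
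\begin{equation}\label{current}
\partial_tJ^0+\operatorname{div}J=0,\qquad (\varrho^2+|J|^2)^{1/2}\le J^0 .
\end{equation}
In particular the charge $\|\psi(t)\|_{L^2}^2$ is conserved. The space $L^2$ is also critical for the scaling of the massless Coulomb problem.

Yang \cite{Y} and Tesfahun \cite{Te} proved global well-posedness and scattering for data small in $H^s$, $s>0$, and the underlying trilinear estimate fails for $s<0$ \cite{Y}. Cho, Hong and Lee \cite{CHL} reached the critical scaling, assuming that $\|(1-\Delta_{\mathbb S^2})^{\sigma/2}\psi_0\|_{L^2}$ is small for some $\sigma>0$. A hypothesis of this kind had been used for the Dirac--Klein--Gordon system \cite{CH}. It is still present in the later work on the massless equation \cite{Ho} and on conditional or nearly Majorana large data \cite{CHL2,CHO}. It is not needed in two space dimensions \cite{CL}.

\subsection*{Scattering for small charge}
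We remove the angular hypothesis, and we require smallness of the conserved quantity only. The space $F^s$ below is the usual $V^2$-based resolution space; see Section~3.

\begin{thm}\label{thm}
Let $b>0$. There is $\delta>0$ such that the following hold on the ball $\mathcal U=\{\|\psi_0\|_{L^2}<\delta\}$.
\begin{enumerate}[(i)]
\item For every $\psi_0\in\mathcal U$, \eqref{main} has a solution $\psi\in C(\R;L^2)$ which conserves the charge, scatters in $L^2$, and satisfies
\[
\sum_\lambda\Big(\|P_\lambda\psi\|_{L^\infty_tL^2_x}^2+\lambda^{-1}\|P_\lambda\psi\|_{L^4_{t,x}}^2\Big)\lesssim\|\psi_0\|_{L^2}^2 .
\]
\item Let $s>0$. For every $\psi_0\in\mathcal U\cap H^s$ there is a unique solution in $C(\R;H^s)\cap F^s$. It scatters in $H^s$, and the solution map is Lipschitz on $H^s$-bounded subsets of $\mathcal U$.
\item The solution map on $\mathcal U\cap H^1$ extends to a dense $G_\delta$ subset of $\mathcal U$ as a continuous map from $L^2$ to $C(\R;L^2)$, the latter with the topology of locally uniform convergence.
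\end{enumerate}
\end{thm}

To our knowledge, global existence under the sole assumption of small charge is new even for Schwartz data. Theorem \ref{thm} does not assert uniqueness for every $L^2$ datum, nor persistence of angular regularity.

\subsection*{Strategy of proof of Theorem \ref{thm}}
The obstruction at $L^2$, described in \cite{Ho}, comes from two half-waves of opposite signs and frequency $\lambda$ which generate a potential of frequency $\mu\ll\lambda$. The null form gives nothing here. Each dyadic $\mu$ contributes equally to the estimates, so the effective coupling is $\delta^2\log\lambda$ rather than $\delta^2$.

\subsubsection*{A small power may be lost}
The contribution of the frequency $\mu$ potential to the $L^4$ norm of the solution gains a fixed power of $\mu/\lambda$. The same is true of the transfer of charge between dyadic frequencies. It therefore suffices to bound this contribution in $U^2$ with a loss $(\lambda/\mu)^\epsilon$.

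\subsubsection*{The resonant interaction}
To obtain such a bound, we test the solution against an approximate solution of the linear equation with potential. The test wave is built by integrating outwards in $r=|x|$, so that its positive energy part moves forward in time and its negative energy part moves backward. By \eqref{current}, a wave of this kind passes each portion of the charge only once. A weighted energy estimate then shows that it grows at most like $\exp(C\delta^2\log(\lambda/\mu))$.

Exponential bounds derived from the charge flux are familiar for Dirac equations in one dimension \cite{D,C,Hu}, and they motivate this step. Trading a logarithm for a small power is in the spirit of \cite{BC}. We also use frequency envelopes \cite{Ta}, a translation representation as in \cite{LP}, and a removal of exceptional boxes reminiscent of \cite{W}.

\subsection*{Organisation}
Section 2 collects the function spaces and the perturbative estimates. Section 3 derives Theorem \ref{thm} from an a priori bound. Section 4 reduces that bound to a linear estimate for the resonant interaction, which is proved in Section 5.

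\subsection*{Notation}
Implicit constants may depend on $b$. For functions of $(t,x)$, $\|\cdot\|_p$ is the $L^p_{t,x}$ norm and $(\cdot,\cdot)$ is the $L^2_{t,x}$ inner product. We write $\hat x=x/|x|$, $x=(x_1,x_\perp)$ and $e_1=(1,0,0)$.

\section{Preliminary setup}
\subsection{Multipliers}
Let $P_\lambda$, $\lambda=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections. The multipliers $P_q$ form a smooth partition of unity adapted to a grid of cubes $q$. A tilde indicates a slightly enlarged multiplier. The operators $C^\pm_{\le d}$ and $C^\pm_{>d}$ localise the modulation, that is, the modulus of the symbol of $L_\pm$. For a given $\mu$ we write $1=\sum_{\tau\ge\mu}S_\tau$, where $S_\tau$ localises to time frequencies of size $\approx\tau$, or $\lesssim\mu$ if $\tau=\mu$. The kernel $\mathsf V_\mu=P_\mu V_b$ satisfies
\begin{equation}\label{Vmu}
\operatorname{supp}\widehat{\mathsf V_\mu}\subset\{|\xi|\le2\mu\},\qquad |\nabla^k\mathsf V_\mu(x)|\lesssim_k\mu^{1+k}\jb{\mu x}^{-100}.
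\end{equation}

\subsection{Adapted function spaces}
A $U^p_\pm$ atom is a function $\sum_j1_{I_j}(t)e^{\mp it\jb\nabla}f_j$, where the intervals $I_j=[t_j,t_{j+1})\cap\R$ form a finite partition of $\R$ and $\sum\|f_j\|_{L^2}^p\le1$. The corresponding atomic space is $U^p_\pm$. The norm of a right continuous $v$ in $V^2_\pm$ is the sum of $\|v\|_{L^\infty L^2}$ and the quadratic variation of $e^{\pm it\jb\nabla}v$. For $F\in L^1L^2$ set
\[
I_\pm F=\int_{-\infty}^te^{\mp i(t-t')\jb\nabla}F(t')\,dt',\qquad \|F\|_{\N_\pm}=\sup\{|(F,v)|:\|v\|_{V^2_\pm}\le1\}.
\]
We omit the sign when it is clear.

\begin{lem}[{\cite[Section 2]{HHK}}]\label{UV}
We have $U^2\subset V^2\subset U^4$ and $\|IF\|_{U^2}\lesssim\|F\|_\N$. The operators $C_{\le d}$ are uniformly bounded on $U^2$, and $\|C_{>d}v\|_2\lesssim d^{-1/2}\|v\|_{V^2}$. If $\|v\|_{V^2}\le1$ and $M\ge2$, then $v=v'+v''$ with $\|v'\|_{U^2}\lesssim\log M$ and $\|v''\|_{U^4}\le M^{-1}$.
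\end{lem}

For bounded multipliers with finitely overlapping supports, such as the $P_q$, the definitions give
\begin{equation}\label{sq}
\sum_q\|P_qu\|_{U^2}^2\lesssim\|u\|_{U^2}^2,\qquad \sum_q\|P_qF\|_\N^2\lesssim\|F\|_\N^2 .
\end{equation}
For $u$ of frequency $\approx\lambda$, let $\|u\|_{\X^\epsilon_\pm}$ be the infimum of the constants $c$ such that for every $M\ge1$ there is a decomposition
\begin{equation}\label{X}
u=u'+u'',\qquad \|u'\|_{U^2_\pm}\le cM^\epsilon,\qquad \|u''\|_4\le c\lambda^{1/2}M^{-1}.
\end{equation}
Cutoffs to time intervals and spatial convolutions with $L^1$ kernels are bounded on $\X^\epsilon$. So $u'$ may be given essentially the same frequency support and polarisation as $u$. For a family of at most $n$ cubes,
\begin{equation}\label{sqX}
\Big(\sum_q\|P_qu\|_{\X^{2\epsilon}}^2\Big)^{1/2}\lesssim n^\epsilon\|u\|_{\X^\epsilon}.
\end{equation}
Indeed, let $u'_M$ come from \eqref{X} at level $nM$. Then $\|P_qu\|_{\X^{2\epsilon}}\lesssim\sum_{M\text{ dyadic}}M^{-2\epsilon}\|P_qu'_M\|_{U^2}+n^{-1}\|u\|_{\X^\epsilon}$, and \eqref{sq} applies.

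\subsection{Auxiliary estimates}
\begin{lem}\label{str}
Let $u$ have frequency $\approx\lambda$. Then $\|u\|_4\lesssim\lambda^{1/2}\|u\|_{U^4}$. If $1\le d\ll\lambda$ and $\widehat u$ is supported in a cube of side $d$, or in a shell $|\jb\xi-E|\le d$, then $\|u\|_4\lesssim(d\lambda)^{1/4}\|u\|_{U^4}$.
\end{lem}
\begin{proof}
It suffices to consider free waves. The first bound is the Strichartz estimate \cite[Lemma 3.1]{BH}. For $\lambda\gg1$, Plancherel's theorem in $t$ and the Stein--Tomas theorem give $\|u\|_{L^4_xL^2_t}\lesssim\lambda^{1/4}\|u(0)\|_{L^2}$. Bernstein's inequality in $t$ gives the second bound.
\end{proof}
In particular $\|u\|_{\X^\epsilon}\lesssim_\epsilon\|u\|_{V^2}$.

\begin{lem}\label{bil}
Let $0<\epsilon\le\frac1{100}$, and let $u_j=\Pi_{\pm_j}u_j$ have frequency $\approx\lambda_j$ and norm at most $1$ in $\X^\epsilon_{\pm_j}$. Put $\mathsf r=\min(\lambda_1,\lambda_2,\mu)/\max(\lambda_1,\lambda_2,\tau)$. Then
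\[
\|S_\tau P_\mu(u_1^\dagger\beta u_2)\|_2\lesssim
\begin{cases}\mu\,\mathsf r^{-4\epsilon}&\text{if }\pm_1\ne\pm_2\text{ and }\mu\ll\lambda_1\approx\lambda_2\approx\tau,\\
\mu\,\mathsf r^{\frac12-4\epsilon}&\text{otherwise.}\end{cases}
\]
When $\pm_1\neq\pm_2$, the condition $u_j=\Pi_{\pm_j}u_j$ is not needed.
\end{lem}
\begin{proof}
We prove the bound with $\epsilon=0$ for $U^2$ functions. The lemma then follows from \eqref{X} with $M=\mathsf r^{-2}$, using $L^4\times L^4$ for the terms containing a factor $u_j''$. Let $\lambda=\max(\lambda_1,\lambda_2)\gtrsim\mu$.

If $\mu\approx\tau\approx\lambda$, use $L^4\times L^4$. If $\tau\gg\lambda$, or if $\tau\ll\lambda$ and the signs differ, one factor has modulation $\gtrsim\max(\lambda,\tau)$. Bernstein's inequality then gives the bound $\min(\lambda_1,\lambda_2,\mu)^{3/2}\max(\lambda,\tau)^{-1/2}$.

In the remaining cases $\mu\ll\lambda$. By \eqref{sq} we may localise both factors within $O(\mu)$ of a frequency $\xi_0$. Note that
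\begin{equation}\label{null}
\Pi_\pm(\xi)\beta-\beta\Pi_\mp(\xi)=\pm\jb\xi^{-1}.
\end{equation}
For equal signs, \eqref{null} and $\Pi_\pm(\xi)-\Pi_\pm(\xi_0)=O(\mu/\lambda)$ gain a factor $\mu/\lambda$, so Lemma \ref{str} gives $(\mu/\lambda)(\mu\lambda)^{1/2}$. For opposite signs the group velocities differ by $\approx1$. Plancherel's theorem and the Cauchy--Schwarz inequality then give, for free waves and hence in $U^2$,
\begin{equation}\label{trans}
\|P_\mu(u_1^\dagger\beta u_2)\|_2\lesssim\mu\|u_1\|_{U^2_\pm}\|u_2\|_{U^2_\mp}.\qedhere
\end{equation}
\end{proof}

In both cases the bound is at most $\mu(\lambda/\mu)^{4\epsilon}\big(\min(\lambda_1,\lambda_2,\tau)/\max(\lambda_1,\lambda_2,\tau)\big)^{1/3}$. Summing over $\tau$, we obtain for four such functions
\begin{equation}\label{quad}
\Big|\int \mathsf V_\mu*(u_1^\dagger\beta u_2)\,u_4^\dagger\beta u_3\,dtdx\Big|\lesssim\Big(\frac{\lambda_{\min}}{\lambda_{\max}}\Big)^{\frac14}\Big(\frac{\lambda_{\max}}\mu\Big)^{8\epsilon}\prod_{j=1}^4\|u_j\|_{\X^\epsilon}.
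\end{equation}
The minimum and maximum are taken over $\lambda_1,\dots,\lambda_4$. The integral vanishes unless the two largest of these are comparable.

\section{Proof of Theorem \ref{thm}}
Write $\psi_{\lambda,\pm}=P_\lambda\psi_\pm$, and define the frequency envelope
\[
c_\lambda=\sum_\nu\min(\lambda/\nu,\nu/\lambda)^\epsilon\|P_\nu\psi_0\|_{L^2}.
\]
\begin{prop}\label{apriori}
There are $\epsilon,\delta>0$ with the following property. Let $\psi\in C([0,T];H^1)$ solve \eqref{main} with $\|\psi_0\|_{L^2}<\delta$, and extend $\psi$ to $\R$ by the free flow. Then, uniformly in $T$,
\[
\|\psi_{\lambda,\pm}\|_{L^\infty L^2}+\lambda^{-1/2}\|\psi_{\lambda,\pm}\|_4+\lambda^{-\epsilon/10}\|\psi_{\lambda,\pm}\|_{V^2_\pm}\lesssim c_\lambda .
\]
\end{prop}
The same holds for negative times. We now deduce the theorem.

\emph{Part (ii).} Define
\[
\|u\|_{F^s}^2=\sum_{\lambda,\pm}\lambda^{2s}\|u_{\lambda,\pm}\|_{V^2_\pm}^2,\qquad \|u\|_{\mathbf D^s}^2=\sum_{\lambda,\pm}\lambda^{2s-1}\|u_{\lambda,\pm}\|_4^2,
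\]
and restrict these norms to intervals by sharp cutoffs. Let $s_0>0$. Sum \eqref{quad} over $\mu$, using an exponent much smaller than $s_0$ in place of $\epsilon$, and take a geometric mean with the trivial bound $\prod\|u_j\|_4$. For some $\vartheta>0$ the quadrilinear form is then bounded by
\[
(\lambda_{\min}/\lambda_{\max})^{1/5}\lambda_{\min}^{s_0}\prod_j\|u_j\|_{V^2}^{1-\vartheta}\big(\lambda_j^{-1/2}\|u_j\|_4\big)^\vartheta .
\]
By Schur's test, the trilinear Duhamel term $\mathcal D$ satisfies, for $s\ge s_0$ and on every interval,
\begin{equation}\label{tame}
\|\mathcal D(u_1,u_2,u_3)\|_{F^s}\lesssim\sum_{j=1}^3\|u_j\|_{F^s}\prod_{k\ne j}\|u_k\|_{F^{s_0}}^{1-\vartheta}\|u_k\|_{\mathbf D^{s_0}}^\vartheta .
\end{equation}

Take $s_0=\min(s,\epsilon/2)$, and first let $\psi_0\in\mathcal U\cap H^\infty$. The nonlinearity is locally Lipschitz on $H^k$ for $k\ge1$, so there is a local solution. On its lifespan, Proposition \ref{apriori} bounds it in $L^\infty H^{s_0}\cap\mathbf D^{s_0}$ by $C\|\psi_0\|_{H^{s_0}}$. Divide the lifespan into intervals on which the $\mathbf D^{s_0}$ norm is sufficiently small; their number depends only on $\|\psi_0\|_{H^{s_0}}$. On each interval, \eqref{tame} and a continuity argument bound the $F^{s_0}$ norm, and then all higher norms. Hence $\psi$ is global, and $\|\psi\|_{F^s}\le C(\|\psi_0\|_{H^s})$.

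The same subdivision and \eqref{tame} bound the difference of any two solutions in $F^s$ by the difference of their data. Existence, uniqueness and Lipschitz dependence follow by density. Scattering holds because functions of finite quadratic variation have limits at $\pm\infty$.

\emph{Part (i).} Let $\psi_0^n\in\mathcal U\cap H^1$ converge to $\psi_0$ in $L^2$. The envelopes converge in $\ell^2$, so the high frequency tails of the solutions $\psi^n$ are uniformly small in $L^\infty L^2$. By \eqref{current}, their spatial tails are uniformly small on bounded time intervals. Since $V_b\in L^2$, the nonlinearity is a continuous cubic map $L^2\to L^1\subset H^{-2}$, so $\partial_t\psi^n$ is bounded in $H^{-2}$. A subsequence therefore converges in $C_{\rm loc}(\R;L^2)$ to a solution $\psi$. It conserves the charge and inherits the bounds of Proposition \ref{apriori}. Each $\psi_{\lambda,\pm}$ lies in $V^2_\pm$ and hence scatters. As $c_\lambda\in\ell^2$, $\psi$ scatters in $L^2$.

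\emph{Part (iii).} If $\psi_0\in H^1$ in the last argument, then $c_\lambda\lesssim\lambda^{-\epsilon}$. Every subsequential limit then lies in $F^{\epsilon/2}$, so it is the solution from (ii). Thus the $L^2$-oscillation of the densely defined solution map vanishes at every point of $\mathcal U\cap H^1$. The set where the oscillation vanishes is a $G_\delta$, and the map extends continuously to it.\qed

\section{Proof of Proposition \ref{apriori}}
The main input is a linear estimate, which we state at unit frequency. In it, $L_\pm$ and the function spaces are defined with $\jb\xi_m=(m^2+|\xi|^2)^{1/2}$ and $\lambda=1$.

\begin{prop}\label{key}
There is a small absolute constant $\eta>0$ such that the following holds for $0<m\le\theta\ll1$ and $Q\ll1$. Let $\phi=\sum_\nu\phi_\nu\in L^1L^\infty$, where $\nu$ runs over some of the numbers $2^km\in[m,\theta]$. Assume that $\phi_\nu=\mathsf V_\nu*\varrho$ is real, that the kernels obey \eqref{Vmu}, and that
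\begin{equation}\label{hyp}
\|\phi_\nu\|_2\le\nu^{-1-\eta}.
\end{equation}
Assume that \eqref{current} holds for a smooth current with $\int J^0dx=Q$. Let $u_+,u_-,v$ have spatial Fourier support in $B(e_1,\theta)$, and suppose that
\[
L_\pm u_\pm=i\phi\beta u_\mp+g_\pm,\qquad u_\pm\in C(\R;L^2),\quad g_\pm\in L^1L^2 .
\]
Then, for each $\mu\ge\theta^{1+\eta}$ among the $\nu$,
\[
|(\phi_\mu u_\pm,v)|\lesssim\big(\theta^{-CQ}\mathcal G+\theta^\eta\mathcal X\big)\|v\|_{U^2_\mp},
\]
where
\[
\mathcal G=\sum_\pm\Big(\limsup_{|t|\to\infty}\|u_\pm(t)\|_{L^2}+\|g_\pm\|_{\N_\pm}\Big),\qquad
\mathcal X=\sum_\pm\big(\|u_\pm\|_{\X^\eta_\pm}+m^\eta\|u_\pm\|_{U^2_\pm}\big).
\]
\end{prop}

Set $\epsilon=\eta/100$ and assume $\psi_0\neq0$. In the rest of this section,
\[
\phi=1_{[0,T)}V_b*(\psi^\dagger\beta\psi),\qquad\phi_\mu=P_\mu\phi,\qquad G^\pm_{\lambda,\mu}=\Pi_\pm P_\lambda(\phi_\mu\beta\psi),\qquad h=\mu/\lambda .
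\]
Thus $\psi_{\lambda,\pm}$ is a free wave plus $i\sum_\mu I_\pm G^\pm_{\lambda,\mu}$. The quantity $\sup_{\lambda,\pm}c_\lambda^{-1}\|\psi_{\lambda,\pm}\|_{\X^\epsilon}$ is at most $1$ for $T=0$. It is continuous in $T$, since the nonlinearity is bounded in $H^1$ and $c_\lambda\ge\lambda^{-\epsilon}c_1$. We assume that it is at most $3$, and show that it is at most $2$.

\subsection{Perturbative bounds}
In \eqref{quad}, bound the input of highest frequency by $(\lambda_{\max}/\lambda)^\epsilon c_\lambda$ and the other two inputs by $C\delta$. This gives
\begin{equation}\label{P1}
\|G^\pm_{\lambda,\mu}\|_\N\lesssim\delta^2h^{-8\epsilon}c_\lambda\quad\text{for all }\lambda,\mu,\qquad\text{hence}\quad\|\psi_{\lambda,\pm}\|_{U^2}\lesssim\lambda^{8\epsilon}c_\lambda .
\end{equation}
Summing Lemma \ref{bil} over $\lambda_1,\lambda_2$ gives
\begin{equation}\label{phi}
\|S_\tau\phi_\mu\|_2\lesssim\delta^2\mu^{-1}(\tau/\mu)^{4\epsilon}.
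\end{equation}
For $\mu\ll\lambda$, let $\phi^\flat_\mu$ be a smooth even truncation of $\phi_\mu$ to time frequencies at most $C\lambda$, with $C$ large. By \eqref{phi} and the second case of Lemma \ref{bil},
\begin{equation}\label{nonres}
\|\Pi_\pm\widetilde P_\lambda(\phi_\mu\beta\psi-\phi_\mu^\flat\beta\psi_\mp)\|_{\N_\pm}\lesssim\delta^2h^{1/3}c_\lambda .
\end{equation}

Next, the change of $\|P_\lambda\psi\|_{L^2}^2$ is the time integral of $2\sum_\mu\operatorname{Re}\langle i\phi_\mu\beta\psi,P_\lambda^2\psi\rangle_{L^2_x}$. As in \eqref{P1}, the terms $\mu\gtrsim\lambda$ contribute $O(\delta^2c_\lambda^2)$. For $\mu\ll\lambda$ only the commutator $[P_\lambda^2,\phi_\mu]$ contributes, because $\phi_\mu\beta$ is self-adjoint. It is an average of products of translates of $\lambda^{-1}\nabla\phi_\mu$ and $\widetilde P_\lambda\psi$. By \eqref{phi} and Lemma \ref{bil} it contributes $O(\delta^2h^{1-8\epsilon}c_\lambda^2)$. Hence
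\begin{equation}\label{P3}
\|P_\lambda\psi\|_{L^\infty L^2}\lesssim c_\lambda .
\end{equation}

\subsection{A gain in $L^4$}
We claim that for $\mu\ll\lambda$,
\begin{equation}\label{P2}
\|I_\pm G^\pm_{\lambda,\mu}\|_4\lesssim\delta^2\lambda^{1/2}h^{1/10}c_\lambda .
\end{equation}
Let $d=(\mu\lambda)^{1/2}$, and let $P^j$ project onto $jd\le\jb\xi<(j+1)d$. Only $O(h^{-1/2})$ shells matter. Since $(d\lambda)^{1/4}=\lambda^{1/2}h^{1/8}$, by Lemma \ref{str} it suffices to show that
\[
\sum_j\|P^jG^\pm_{\lambda,\mu}\|_\N\lesssim\delta^2h^{-8\epsilon}c_\lambda .
\]
By \eqref{sq}, the part in \eqref{nonres} contributes $\delta^2h^{1/3-1/4}c_\lambda$. For the remaining part, let $v=\sum_jv_j$ with $v_j=P^jv_j$. For $u,v$ of frequency $\approx\lambda$ we have
\begin{equation}\label{shell}
\|P_\mu(u^\dagger\beta v)\|_2\lesssim\mu\|u\|_{U^2_\mp}\sup_j\|v_j\|_{U^2_\pm}.
\end{equation}
Indeed, $v_j$ interacts only with $u_j=(P^{j-1}+P^j+P^{j+1})u$. The products of the parts of modulation $\le d$ have time frequencies of modulus $2jd+O(d)$. They are thus almost orthogonal, and \eqref{trans} applies. The other parts contribute $\sum_j\mu^{3/2}d^{-1/2}\|u_j\|_{U^2}\lesssim\mu\|u\|_{U^2}$, which proves \eqref{shell}.

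By \eqref{X} with $M=h^{-2}$, \eqref{shell} extends to $u\in\X^\epsilon$ and $v_j\in V^2$ with a loss $h^{-4\epsilon}$. Together with \eqref{phi}, this proves \eqref{P2}.

\subsection{Improving the exponent}
Given $0<\varsigma<1$, we show that for small $\delta$,
\begin{equation}\label{imp}
\|G^\pm_{\lambda,\mu}\|_\N\le\varsigma h^{-\epsilon/10}c_\lambda\qquad\text{for all }\lambda,\mu .
\end{equation}
For $h\ge h_0$, with $h_0=h_0(\varsigma)$ chosen below, this follows from \eqref{P1}. For $h<h_0$ we use induction on $\lambda/\mu$.

Put $\mu_1=h^{-\eta/4}\mu$, $\mu_2=h^{-\eta/2}\mu$ and $\phi^\flat=\sum_{\nu\le\mu_1}\phi_\nu^\flat$. Let $q$ run over the cubes of side $\mu_2$ in the region $|\xi|\approx\lambda$, and put $u^q_\pm=P_q\psi_\pm$. By \eqref{null}, $L_\pm u_\pm^q=i\phi^\flat\beta u^q_\mp+g^q_\pm$, where
\begin{align*}
-ig^q_\pm={}&P_q\Pi_\pm\sum_{\nu>\mu_1}\phi_\nu\beta\psi+P_q\Pi_\pm\sum_{\nu\le\mu_1}(\phi_\nu\beta\psi-\phi^\flat_\nu\beta\psi_\mp)\\
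&+[P_q\Pi_\pm,\phi^\flat]\beta\psi_\mp\pm\phi^\flat\jb\nabla^{-1}P_q\psi_\mp .
\end{align*}
We estimate this in $\ell^2_q\N_\pm$. The first term is $O((\lambda/\mu_1)^{\epsilon/10}c_\lambda)$ by \eqref{sq} and the induction hypothesis. The second is $O(c_\lambda)$ by \eqref{nonres}. By \eqref{phi}, Lemma \ref{bil} for $\X^{2\epsilon}$, and \eqref{sqX} with $n=h^{-3}$, the last two are bounded by
\[
\sum_{\nu\le\mu_1}\frac\nu{\mu_2}\Big(\frac\lambda\nu\Big)^{12\epsilon}h^{-3\epsilon}c_\lambda\lesssim h^{\eta/4-15\epsilon}c_\lambda\le c_\lambda .
\]

For each $q$, rotate and rescale, preserving the $L^2_x$ norm, so that the centre of $q$ becomes $e_1$. Then $m\approx\lambda^{-1}$ and $\theta\approx h^{1-\eta/2}$, and \eqref{hyp} follows from \eqref{phi}. The potential $\phi^\flat$ is generated by the density $k*(1_{[0,T)}\psi^\dagger\beta\psi)$, for a space-time Schwartz function $k$. This density satisfies \eqref{current} with the current $C\jb{(t,x)}^{-10}*(J^0,J)$, whose charge is $Q\lesssim\delta^2$. So Proposition \ref{key} applies.

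The norm $\|u^q_\pm(t)\|_{L^2}$ is constant for $t\le0$ and for $t\ge T$. Hence \eqref{P3}, \eqref{sqX} and \eqref{P1} give
\[
\|\mathcal G_q\|_{\ell^2}\lesssim(\lambda/\mu_1)^{\epsilon/10}c_\lambda,\qquad\|\mathcal X_q\|_{\ell^2}\lesssim h^{-3\epsilon}c_\lambda .
\]
Summing over $q$, we find for $v$ of frequency $\approx\lambda$ that
\[
|(\phi^\flat_\mu\beta\psi_\mp,v)|\lesssim h^{-C\delta^2}(\lambda/\mu_1)^{\epsilon/10}c_\lambda\|v\|_{U^2_\pm}.
\]
For $\|v\|_{V^2_\pm}\le1$, use Lemma \ref{UV} with $M=h^{-3}$. The part $v''$ contributes $O(c_\lambda)$ by H\"older's inequality. Together with \eqref{nonres}, this gives
\[
\|G^\pm_{\lambda,\mu}\|_\N\lesssim\log(1/h)\,h^{\eta\epsilon/40-C\delta^2}\,h^{-\epsilon/10}c_\lambda .
\]
This proves \eqref{imp} if $C\delta^2\le\eta\epsilon/80$ and $h_0$ is small enough.

Finally, given $M\ge1$, split $\sum_\mu I_\pm G^\pm_{\lambda,\mu}$ at $h=cM^{-10}$, with $c$ a small constant. By \eqref{imp} the upper part is $O(\varsigma M^\epsilon c_\lambda)$ in $U^2$. By \eqref{P2} the lower part is $O(\delta^2\lambda^{1/2}M^{-1}c_\lambda)$ in $L^4$. For small $\varsigma$ and $\delta$ we get $\|\psi_{\lambda,\pm}\|_{\X^\epsilon}\le2c_\lambda$, which closes the bootstrap. Proposition \ref{apriori} follows from this bound, \eqref{P3} and \eqref{imp}.\qed

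\section{Resonant interactions: Proof of Proposition \ref{key}}
By time reversal it suffices to estimate $(u_+,\phi_\mu v)$ for $\|v\|_{U^2_-}=1$. Put $Z=\theta^{-\eta}$. In expressions such as $Z^C$ and $R^{C\eta}$, the constant $C$ is absolute and independent of $\eta$. We choose $\eta$ small in terms of these finitely many constants, and then take $Q$ so small that each factor $\theta^{-CQ}$ is at most $Z$. Let $\chi(\xi)$ be a smooth cutoff adapted to $B(e_1,4\theta)$ and equal to $1$ on $B(e_1,3\theta)$.

\subsection{Kernel and flux estimates}
Let $\Omega=\{x:|\hat x-e_1|<\frac1{10}\}$. For $W\ge0$ on $\R^{1+3}$, let $[W]$ be the supremum, over all space-time translates of $W$, of
\[
\int_{\R^3}W(x_1,x)\,dx+\sum_\pm\int_{\pm\Omega}W(\pm|x|,x)\,dx .
\]
If $w$ has Fourier support in $B(e_1,4\theta)$, then
\begin{equation}\label{flux}
[|w|^2]\lesssim\|w\|_{U^2_-}^2 .
\end{equation}
Indeed, each of the three surfaces is a graph $t=\Gamma(x)$ over a convex set, with $|\nabla\Gamma-e_1|\le\frac1{10}$. For free waves, the $TT^*$ kernel of the trace has phase $(x-x')\cdot\xi+(\Gamma(x)-\Gamma(x'))\jb\xi_m$. Its gradient is $\gtrsim|x-x'|$ on a fixed neighbourhood of $e_1$, so Schur's test applies.

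Let $\K(t,x)$ be the supremum of $|\int\mathfrak m(\xi)e^{i(x\cdot\xi-t\jb\xi_m)}d\xi|$ over all $\mathfrak m$ supported in $B(e_1,4\theta)$ with $|\nabla^k\mathfrak m|\le\theta^{-k}$ for $k\le20$. For $T\ge\theta^{-2}$ put
\[
\mathcal T_T=\{|t|\le T,\ |x-te_1|\le C\theta T\},\qquad k(T)=T^{-1}+\theta m^{3/2}.
\]
\begin{lem}\label{ker}
We have $\K\lesssim\theta^3\jb{\theta^2t}^{-1}$, and
\[
\int\K W\lesssim\theta^2[W],\qquad\int_{\mathcal T_T^c}\K W\lesssim k(T)[W],\qquad\sup_x\int_{|t|\ge T}\K\,dt\lesssim k(T).
\]
\end{lem}
\begin{proof}
Clearly $\K\lesssim\theta^3$, which handles $\mathcal T_{\theta^{-2}}$. If $|x-te_1|\ge C\theta\max(|t|,T)$, non-stationary phase gives
\[
\K\lesssim\theta^3\jb{\theta(x-te_1)}^{-20}\lesssim\theta T^{-1}\jb{\theta(x_1-t)}^{-2}.
\]
Foliating by planes, this region contributes $T^{-1}[W]$.

There remains the sector $|x-te_1|\le C\theta|t|$, $|t|\ge T$. The kernel of $\mathfrak m$ is the convolution of a function $O(\theta^3\jb{\theta x}^{-20})$ with the radial kernel $|x|^{-1}(\kappa(t,|x|)-\kappa(t,-|x|))$. Here
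\[
\kappa(t,r)=\int\mathfrak m_0\Big(\frac{p-1}\theta\Big)e^{i(rp-t\jb p_m)}p\,dp
\]
for a fixed bump function $\mathfrak m_0$. On its support, $\partial_p\jb p_m=1+O(m^2)$ and $\partial_p^2\jb p_m\approx m^2$. Van der Corput's lemma and non-stationary phase therefore give, in the sector,
\[
\K\lesssim\frac\theta{|t|}\jb{\theta^2m^2t}^{-1/2}\Big\langle\frac{|x|-|t|}{\theta^{-1}+m^2|t|}\Big\rangle^{-2}.
\]
Foliating by cones, the part $|t|\approx T'$ contributes $\big(1/T'+\theta m^2\jb{\theta^2m^2T'}^{-1/2}\big)[W]$. The sum over dyadic $T'\ge T$ is $\lesssim(T^{-1}+\theta m^2\log\frac1m)[W]$. The same pointwise bounds give the last estimate.
\end{proof}

\subsection{Reduction to a few boxes}
Tile $\R^{1+3}$ by boxes $\mathcal B$ of size $\theta^{-2}$ in $t,x_1$ and of size $\theta^{-1}$ in $x_\perp$.

\begin{lem}\label{sparse}
Let $1\le D\le\theta^{-1/8}$. Suppose that $\|\Phi\|_2\le1$, and that $\|\Phi\|_{L^2(\mathcal B)}\lesssim D^{-10}$ for every $\mathcal B$. If $u$ has Fourier support in $B(e_1,3\theta)$, then $|(u,\Phi v)|\lesssim\theta D^{-1/2}\|u\|_{U^2_+}$.
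\end{lem}
\begin{proof}
For an atom $u$, apply $TT^*$ and the Cauchy--Schwarz inequality on each of its intervals. This gives $|(u,\Phi v)|^2\lesssim\int|\Phi|^2\,(\K*|v|^2)$. To bound the right side we may assume that $v$ is a free wave.

Let $T=D\theta^{-2}$. By \eqref{flux} and Lemma \ref{ker}, the part of $\K$ outside $\mathcal T_T$ contributes $O(\theta^2/D)$. The rest is at most $C\theta^3\int W|v|^2$, where $W=|\Phi|^2*1_{\mathcal T_T}$. By $TT^*$ and Schur's test,
\[
\int W|v|^2\lesssim\sup_{t_0,x_0}\int\K(t,x)W(t_0-t,x_0+x)\,dtdx .
\]
The time reflection of $1_{\mathcal T_T}$ has $[\,\cdot\,]\lesssim(D/\theta)^3$, since $x\mapsto x+\Gamma(x)e_1$ is bi-Lipschitz. Split the last integral at $\mathcal T_{T'}$, where $T'=D^4\theta^{-2}$. The inner part involves $\Phi$ on only $O(D^{16})$ boxes. So Lemma \ref{ker} bounds the integral by
\[
(D/\theta)^3\big(k(T')+\theta^2D^{16}D^{-20}\big)\lesssim\theta^{-1}D^{-1}.\qedhere
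\]
\end{proof}

Take $\Phi=\mu^{1+\eta}\phi_\mu$ and $D=Z^{12}$, and note that $\mu^{-1-\eta}\le Z^3/\theta$. Let $\zeta_{\mathcal B}$ be a smooth partition of unity adapted to the doubled boxes. There are $n\lesssim Z^{240}$ boxes with $\|\Phi\|_{L^2(2\mathcal B)}\ge D^{-10}$. Index them by $i$, call their centres $(t_i,x^i)$, and put
\[
F_i=\zeta_i\phi_\mu v .
\]
For the other boxes, decompose $u_+$ by \eqref{X} with $M=\theta^{-2}$. By Lemma \ref{sparse} and H\"older's inequality they contribute $O((Z^5D^{-1/2}+Z^3\theta)\mathcal X)=O(Z^{-1}\mathcal X)$. It remains to estimate $\sum_i(u_+,F_i)$.

\subsection{A one-dimensional estimate}
This subsection contains the main use of the conservation law. Let $\partial_\pm=\partial_r\pm\partial_t$ and $r_0=\theta^{-2}$. For $N\ge2$ put
\[
E=\{(t,r):r\ge r_0,\ \min_i|t-t_i|\le r\},\qquad\Phi_N(t,r)=\int\frac{|\varrho(t,x)|}{\big|r-|x|\big|+r/N}\,dx .
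\]
For functions of $(t,r)$ with values in a Hilbert space, set
\[
\|f\|_{\Y_\pm}^2=\int\Big(\int|f(c\pm r,r)|\,dr\Big)^2dc,\qquad\nn A=\sum_\pm\|\partial_\pm A_\pm\|_{\Y_\pm}.
\]
\begin{lem}\label{oneD}
Let $A_\pm$ be supported in $E$, with $\nn A<\infty$. Then $\|\Phi_NA_\mp\|_{\Y_\pm}\lesssim\log(nN)\nn A$. If moreover $|\partial_\pm A_\pm|\le C_1\Phi_N|A_\mp|+|f_\pm|$, and $Q$ is small in terms of $C_1$, then
\[
\nn A\lesssim(nN)^{CQ}\sum_\pm\|f_\pm\|_{\Y_\pm}.
\]
\end{lem}
\begin{proof}
We construct weights $W_\pm$ on $E$, nondecreasing in $r$ along the lines $t=c\pm r$, and functions $a_\pm\ge0$, such that almost everywhere
\begin{equation}\label{W}
0\le W_\pm\lesssim Q\log(nN),\quad|W_+-W_-|\lesssim Q,\quad\partial_\pm W_\pm\ge a_\pm,\quad a_+a_-\ge\Phi_N^2 .
\end{equation}

\emph{Step 1: reduction to one trajectory.} Add $Qe^{-|x|^2}$ to $J^0$, and let $\mathsf q(t,r)=\int_{|x|<r}J^0dx$. By \eqref{current}, $|\partial_t\mathsf q|<\partial_r\mathsf q$ and $\int_{|x|=r}|\varrho|\le(\partial_+\mathsf q\,\partial_-\mathsf q)^{1/2}$. The level sets of $\mathsf q$ are thus curves $r=y(t)$ with $|\dot y|<1$. Taking $\mathsf q$ as the variable of integration, we see that $\Phi_N$ is at most a superposition, of total mass $O(Q)$, of the functions
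\[
\Psi(t,r)=\frac{\sqrt{1-\dot y(t)^2}}{|r-y(t)|+r/N}.
\]
By the Cauchy--Schwarz inequality, weights can be superposed as well. So it suffices to obtain \eqref{W} for one such $\Psi$, with $1$ in place of $Q$.

\emph{Step 2: the weights.} Put $\ell_i=y(t_i)+r_0$ and $\ell(t,r)=\min\{\ell_i:|t-t_i|\le r\}$. The function $\ell$ is nonincreasing along both families of lines. Each line therefore passes through the following zones in order.

In the zone $r<\ell/6$ we have $y-r\ge\ell-3r\ge\ell/2$. We take $W_\pm=2r/\ell$ and $a_\pm=2/\ell$.

In the zone $\ell/6\le r<N\ell$ we have $y\le7r$. We take
\[
W_\pm=\operatorname{sgn}(r-y)\log\Big(1+\frac{N|r-y|}r\Big)+\log\frac r\ell+C\log N .
\]
Differentiation gives $\partial_\pm W_\pm\ge a_\pm:=(1\mp\dot y)/(|r-y|+r/N)$.

In the zone $r\ge N\ell$, the set $\mathsf I=\{i:|t-t_i|\le r,\ N\ell_i\le r\}$ is nonempty and increases along the lines. For $i\in\mathsf I$ put
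\[
p=r-|t-t_i|,\qquad d=|t-t_i|+\ell_i-y>0,\qquad G_i=\operatorname{sgn}(t-t_i)\arctan\sqrt{d/p}.
\]
Then $p+d\le|r-y|+r/N$. For $t>t_i$,
\[
\partial_+G_i=\frac{(1-\dot y)\sqrt{p/d}}{2(p+d)},\qquad-\partial_-G_i\ge\frac{\sqrt{d/p}}{p+d},
\]
and the product of these is at least $\Psi^2/4$. The case $t<t_i$ is symmetric, and the jumps of $\pm G_i$ at $t=t_i$ are upward along $t=c\pm r$. We take
\[
W_\pm=C'\log N+2e^\pi\log\sum_{i\in\mathsf I}e^{\pm G_i},\qquad a_\pm=\frac2{\#\mathsf I}\sum_{i\in\mathsf I}(\pm\partial_\pm G_i).
\]
Then $\partial_\pm W_\pm\ge a_\pm$, and $a_+a_-\ge\Psi^2$ by the Cauchy--Schwarz inequality. For $1\ll C\ll C'$ the jumps between zones are upward. This proves \eqref{W}.

\emph{Step 3: the estimates.} Let $\mathsf h=CQ\log(nN)$ be an upper bound for $W_\pm$. The Cauchy--Schwarz inequality along the lines gives
\begin{equation}\label{CS}
\|\Phi_NA_\mp\|_{\Y_\pm}^2\le\mathsf h\iint a_\mp|A_\mp|^2\le\mathsf h^2\nn A^2 ,
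\end{equation}
which is the first claim. Now integrate $\sum_\pm\partial_\pm(e^{-KW_\pm}|A_\pm|^2)$ over $E$, with $K=10C_1$. For small $Q$ the two exponentials differ by a factor at most $2$. The terms $2C_1\sqrt{a_+a_-}|A_+||A_-|$ are then absorbed by the terms $-Ka_\pm|A_\pm|^2$, and we get
\[
\sum_\pm\iint a_\pm|A_\pm|^2\lesssim e^{K\mathsf h}\,\nn A\sum_\pm\|f_\pm\|_{\Y_\pm}.
\]
Combining this with the first inequality in \eqref{CS} and the hypothesis gives the second claim.
\end{proof}

\subsection{A radial parametrix}
On $\Omega$ we use the coordinates $r=|x|$ and $X=\theta x_\perp\in\R^2$. From now on $s=\theta^2r$. Put
\[
\U(s)=e^{is\Delta_X/2},\qquad c_0=\jb1_m-1,\qquad y(\xi)=\frac{\xi_\perp}{\theta|\xi|}.
\]
Fix smooth functions $\chi_0,\chi_1$ of $\hat x$, supported in $\Omega$, with $\chi_0=1$ near $e_1$ and $\chi_1\chi_0=\chi_0$. For $a=a(r,X)$, with Fourier transform $\widehat a$ in $X$, define
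\begin{align*}
\widehat{\I a}(\xi)&=\frac{\chi(\xi)}{\theta|\xi|}\int_\R e^{-ir\jb\xi_m}\,\widehat a(r,y(\xi))\,dr,\\
\J a(x)&=\theta\chi_0(\hat x)\,e^{-ic_0r-i|X|^2/2s}\,[\U(s)a(r)](X).
\end{align*}
Then $\|\I a\|_{L^2}\lesssim\|a\|_{L^2}$, and the norm of $\J a$ in $L^2(\{|x|=r\})$ is $\lesssim\|a(r)\|_{L^2}$. The operator $\I$ turns the free flow into a translation:
\begin{equation}\label{LI}
L_\pm\I A=\I(\partial_t\pm\partial_r)A .
\end{equation}
The operator $\J$ is adapted to the potential. With $\M_\nu(t,r)=\U(-s)\,\chi_1\phi_\nu\,\U(s)$ and $\M=\sum_\nu\M_\nu$, we have $\phi\J a=\J\M a$. The next lemma shows that $\I$ and $\J$ nearly agree.

\begin{lem}\label{IJ}
If $a$ is supported where $s\approx S\ge1$ and $|X|\lesssim\Lambda$, with $\Lambda\ge1$, then
\[
\|\I a-\chi(-i\nabla)\J a\|_{L^2}\lesssim\theta\Lambda^{10}\big(S^{-1}+m^2\theta^{-2}S\big)\|a\|_{L^2}.
\]
\end{lem}
\begin{proof}
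Let $Y_r=e^{-i\Delta/2s}\widehat a(r)$, so that $|\nabla^kY_r|\lesssim\Lambda^{k+1}\|a(r)\|_{L^2}$. The formula for the Schr\"odinger kernel gives $\J a=\theta(2\pi is)^{-1}\chi_0e^{-ic_0r}Y_r(y(x))$.

Let $\xi=p\omega'\in\operatorname{supp}\chi$ with $|\omega'|=1$. Choose a rotation $\mathcal O=I+O(\theta)$ with $\mathcal Oe_1=\omega'$, and parametrise the sphere by
\[
\omega(z)=\mathcal O\Big(1-\tfrac12\theta^2|z|^2,\ \theta z\sqrt{1-\theta^2|z|^2/4}\Big),\qquad z\in\R^2,\ |z|<2/\theta.
\]
Then $d\omega=\theta^2dz$ and $\omega\cdot\omega'=1-\theta^2|z|^2/2$. In polar coordinates we obtain the exact formula
\[
\widehat{\J a}(\xi)=\frac1{\theta p}\int e^{-ir(p+c_0)}\big[e^{i\Delta/2s}\widetilde Y_r\big](0)\,dr,\qquad\widetilde Y_r(z)=(\chi_0\cdot Y_r\circ y)\big(\omega(z/\sqrt p)\big).
\]
Write $\widetilde Y_r(z)=Y_r(y(\xi)+z)+\mathsf e(z)$. The first term contributes $\widehat a(r,y(\xi))$ to the bracket. Since $y(\omega(z/\sqrt p))=y(\xi)+z+O(\theta\jb z^2)$, together with derivatives,
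\[
\mathsf e(0)=0,\qquad|\nabla^k\mathsf e|+\theta|\nabla^k\partial_p\mathsf e|\lesssim\theta\jb z^2\Lambda^{k+2}\|a(r)\|_{L^2}.
\]
For $0<\tau\lesssim1$, integration by parts in $|z|\ge1$ gives $|e^{i\tau\Delta}f(0)|\lesssim\sum_{k\le5}\|\jb z^{-2}\nabla^kf\|_{L^\infty}$. Apply this to $f=\Delta\mathsf e$ and integrate over $0<\tau<1/2s$. We find that $[e^{i\Delta/2s}\mathsf e](0)$ and its $\theta\partial_p$ derivative are $O(\theta\Lambda^{10}S^{-1}\|a(r)\|_{L^2})$.

Likewise, $e^{ir(\jb p_m-p-c_0)}-1$ and its $\theta\partial_p$ derivative are $O(\theta m^2r)$. The lemma follows from Plancherel's theorem in $r$, after the $p$-dependence of these amplitudes is removed by Sobolev's inequality on $|p-1|\le4\theta$.
\end{proof}

\subsection{Construction of the test wave}
Let $D_1=(nZ)^{16}$. Tile $\R^3$ by cells of size $D_1\theta^{-2}$ in $x_1$ and $D_1\theta^{-1}$ in $x_\perp$. Write $i\in\mathcal C$ if $x^i$ lies in the cell $\mathcal C$. For each cell choose the spatial origin so that
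\[
s_i:=\theta^2x^i_1\in[D_1,2D_1],\qquad X_i:=\theta x^i_\perp=O(D_1)\qquad(i\in\mathcal C).
\]
All objects attached to $i$, including $\I$, $\J$, $\M$ and $\Phi_N$, refer to this origin. On $\operatorname{supp}\zeta_i$ we have $|r-x_1|\lesssim D_1\le\mu^{-1}$ and $|s-s_i|+|X-X_i|\lesssim1$.

Fix $\Lambda_0=Z^C\ge ZD_1$, to be chosen at the end. Put
\[
\Lambda(s)=\Lambda_0s^{1/1000},\qquad s_\infty=\theta^{-1/10}(\theta/m)^{6/5},\qquad r_\infty=\theta^{-2}s_\infty .
\]
Let $\Xi=\Xi_0(X/\Lambda(s))$, where $\Xi_0\in C_0^\infty(\R^2)$ equals $1$ near the origin.

\subsubsection*{Transverse norms}
The norms
\[
\|a\|_{\Sigma_i^\sigma}=\|\jb{X-X_i}^\sigma\U(s_i)a\|_{L^2}+\|a\|_{H^\sigma}
\]
are conjugates of the Sobolev norms of the harmonic oscillator, so they form an interpolation scale. From $\U(s)X\U(-s)=X+is\nabla$ and interpolation we obtain three facts. Changing $s_i$ by $O(1)$ gives an equivalent norm. The cutoff $\Xi$ is bounded on $\Sigma_i^\sigma$ for $\sigma\le1$. Finally,
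\begin{equation}\label{tail}
\|(1-\Xi)a\|_{L^2}\lesssim_\sigma(D_1/\Lambda(s))^\sigma\|a\|_{\Sigma_i^\sigma}\qquad(\sigma\ge0).
\end{equation}
Put
\[
\mathsf m_\nu(t,r)=\|\chi_1\phi_\nu\|_{L^\infty_X}+\|\nabla_X(\chi_1\phi_\nu)\|_{L^2_X},\qquad\mathsf d_\nu(t,r)=\int\nu\jb{\nu(r-|x|)}^{-10}|\varrho(t,x)|\,dx .
\]
By \eqref{Vmu}, $\mathsf m_\nu\lesssim\mathsf d_\nu\lesssim\nu$ and $\|\chi_1\phi_\nu\|_{L^4_X}\lesssim(\theta/\nu)^{1/2}\mathsf d_\nu$. Also $\sum_{\nu r\le N}\mathsf d_\nu\lesssim\Phi_N$.

On $\R^2$, functions in the scale invariant space $L^\infty\cap\dot H^1$ are multipliers of $H^\sigma$ for $0\le\sigma\le\frac12$. This follows from the fractional Leibniz rule and $H^{1/2}\subset L^4$. Up to quadratic phases, $\U(s-s_i)$ is a dilated Fourier transform. Consequently
\begin{equation}\label{mult}
\begin{aligned}
\|\M_\nu a\|_{\Sigma_i^\sigma}&\lesssim\mathsf m_\nu\|a\|_{\Sigma_i^\sigma}&&(0\le\sigma\le\tfrac12),\\
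\|\M_\nu a\|_{L^2}&\lesssim(\theta\nu r)^{-1/2}\mathsf d_\nu\|a\|_{\Sigma_i^{1/2}}&&(s\ge2s_i).
\end{aligned}
\end{equation}
The second line uses $\|\U(s)a\|_{L^4}\lesssim|s-s_i|^{-1/2}\|a\|_{\Sigma_i^{1/2}}$. We also record two consequences of \eqref{hyp} and Bernstein's inequality:
\begin{equation}\label{bern}
\sum_\nu\|\phi_\nu\|_{L^2L^\infty}\lesssim Z\theta^{1/2},\qquad\|\mathsf m_\nu\|_{L^2_{t,r}}\lesssim\nu\|\phi_\nu\|_2\le\nu^{-\eta}.
\end{equation}

\subsubsection*{The sources}
Define $f_i(t,r,X)$ by $\U(s)f_i=\theta^{-1}e^{ic_0r+i|X|^2/2s}F_i$, so that $\J f_i=F_i$. We claim that
\begin{equation}\label{src}
\sum_{\mathcal C}\Big\|\sum_{i\in\mathcal C}f_i\Big\|_{\Y_+(L^2)}^2\lesssim1,\qquad\|f_i\|_{\Y_+(\Sigma^1_i)}\lesssim1,\qquad\|f_i\|_{L^1_tL^2_r\Sigma^\sigma_i}\lesssim_\sigma Z\theta^{-1/2}.
\end{equation}
Choose $\mathsf w\approx\mu\jb{\mu x}^{-100}$ with Fourier support in $|\xi|\le\mu$, and put $\mathsf j_\pm=\mathsf w*(J^0\pm J^1)$. Then $|\phi_\mu|^2\lesssim\mathsf j_+\mathsf j_-$. By \eqref{current}, the flux through null planes satisfies
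\[
\int(J^0\pm J^1)(c\mp x_1,x)\,dx\le Q .
\]
On $\operatorname{supp}\zeta_i$ we have $\mathsf j_-\lesssim\int\mu\jb{\mu(r-x_1')}^{-100}(J^0-J^1)(t,x')\,dx'$. The integral of this function along any line $t=c+r$ is $O(Q)$. By the Cauchy--Schwarz inequality, the first bound in \eqref{src} therefore reduces to
\begin{equation}\label{kato}
\int_{\mathsf T\times\R^3}\mathsf j_+|v|^2\lesssim\|v\|_{U^2_-}^2 ,
\end{equation}
where $\mathsf T$ is the union of the time supports of the $\zeta_i$. Note that $|\mathsf T|\le\mu^{-3}$.

Since $\mathsf j_+$ has frequency $\le\mu$, in \eqref{kato} we may take $v$ to be a free wave with Fourier support in a cube of side $\mu$. The $TT^*$ kernel is $O(\mu^3\jb{\mu^2t}^{-1})$, by Lemma \ref{ker} at scale $\mu$. It is also $O(\mu^3\jb{\mu(x_1+t)}^{-4})$ for $|x_1+t|\ge C\theta^2|t|$, by integration by parts in $\xi_1$. The integral of $\mathsf j_+$ over a plane $x_1+t=c$, or over a time slice, is $O(\mu^{-2})$.

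Now apply Schur's test. The range $|t|\le\mu^{-2}$ contributes $O(1)$. Each dyadic range $|t|\approx T\in[\mu^{-2},\mu^{-4}]$ contributes $O(\theta^2/\mu+(\mu^2T)^{-1/2})$. The range $|t|\ge\mu^{-4}$ contributes $O(\mu^3|\mathsf T|)$. This proves \eqref{kato}.

At fixed $r$, the $X$-derivatives of $x_1+|X|^2/2s$ are bounded on $\operatorname{supp}\zeta_i$. So differentiating $\U(s)f_i$ in $X$ gives terms of the same form, with $\zeta_i$, $\phi_\mu$ or $v$ possibly replaced by $\theta^{-1}\nabla\zeta_i$, $\theta^{-1}\nabla\phi_\mu$ or $\theta^{-1}(\nabla-ie_1)v$. The second bound in \eqref{src} thus follows like the first. The third follows from \eqref{bern}.

\subsubsection*{The radial system}
Let $A_i=(A_{i,+},A_{i,-})$ solve
\begin{equation}\label{model}
(\partial_t\pm\partial_r)A_{i,\pm}=\Xi H_{i,\pm},\qquad H_{i,\pm}=i\,1_{r\le r_\infty}\M\beta A_{i,\mp}+f_{i,\pm},
\end{equation}
with $f_{i,+}=f_i$, $f_{i,-}=0$, and $A_i=0$ for $r\le r_0$. As an evolution in $r$, this is a bounded perturbation of two translations. The solution is supported in $|t-t_i|\le r$ and $|X|\lesssim\Lambda(\min(s,s_\infty))$. Write $\nn\cdot_\sigma$ for the norm $\nn\cdot$ with values in $\Sigma_i^\sigma$. We claim that
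\begin{equation}\label{A}
\nn{A_i}_{1/4}\lesssim\theta^{-CQ},\qquad\sum_{\mathcal C}\Big[\!\!\Big[\sum_{i\in\mathcal C}A_i\Big]\!\!\Big]_0^2\lesssim\theta^{-CQ}.
\end{equation}
The point is that these bounds do not depend on $m$.

For $j\ge2$ let $N_j=\theta^{-2^j}$. Let $A_i^j$ solve \eqref{model} with $\M$ replaced by $\sum_{\nu r\le N_j}\M_\nu$, so that $A^j_i=A_i$ for large $j$. Lemma \ref{oneD}, \eqref{mult} and \eqref{src} give $\nn{A_i^j}_{1/2}\lesssim N_j^{CQ}$. They also give \eqref{A} for $A^2_i$.

The difference $A_i^{j+1}-A_i^j$ solves the system of level $j+1$, with a source produced by the terms $N_j<\nu r\le N_{j+1}$ acting on $A_i^j$. On the support of these terms $s\ge\theta^{-3}\gg s_i$. The second line of \eqref{mult} and both parts of Lemma \ref{oneD} yield
\[
\nn{A_i^{j+1}-A_i^j}_0\lesssim(\theta N_j)^{-1/2}N_j^{CQ}\log N_j\lesssim N_j^{-1/3}.
\]
By interpolation, $\nn{A_i^{j+1}-A_i^j}_{1/4}\lesssim N_j^{-1/7}$. Summing over $j$ proves \eqref{A}, since $nN_2^{-1/3}\le1$.

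\subsubsection*{The $V^2$ bound}
Set $w_{i,\pm}(t)=\I A_{i,\pm}(t)$ and $w_\pm=\sum_iw_{i,\pm}$. We claim that
\begin{equation}\label{w}
\|w_\pm\|_{V^2_\pm}\lesssim\theta^{-CQ}.
\end{equation}
By \eqref{LI}, $e^{\pm it\jb\nabla_m}w_{i,\pm}(t)=\I[A_{i,\pm}(t,\cdot\pm t)]$. In $L^2_r\Sigma^\sigma_i$, the supremum and the quadratic variation of $t\mapsto A_{i,\pm}(t,\cdot\pm t)$ are at most $\nn{A_i}_\sigma$. The same holds for the sum over a cell, with $\sigma=0$. So when we expand the square of an increment of $w_\pm$, the pairs of equal or adjacent cells are controlled by \eqref{A}.

For $i,i'$ in non-adjacent cells, with corresponding operators $\I,\I'$, we use
\begin{equation}\label{orth}
|\langle\I a,\I'a'\rangle_{L^2_x}|\lesssim D_1^{-1/8}\|a\|_{L^2_r\Sigma_i^{1/4}}\|a'\|_{L^2_r\Sigma_{i'}^{1/4}}.
\end{equation}
These pairs then contribute $n^2Z^2D_1^{-1/8}=1$ in total, which gives \eqref{w}.

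To prove \eqref{orth}, use the coordinates $p=|\xi|$ and $y=y(\xi)$. The $y$-gradients of $x^i\cdot\xi$ and of $X_i\cdot y-s_i|y|^2/2$ differ by $O(\theta D_1)$. Hence $\theta e^{ix^i\cdot\xi}\widehat{\I a}$ is bounded in $L^2_pH^\sigma_y$ by $\|a\|_{L^2_r\Sigma_i^\sigma}$ for $\sigma\le1$, and it is supported in $|y|\lesssim1$. The remaining phase in the inner product is $(x^i-x^{i'})\cdot\xi$, computed in common coordinates. It has the form
\[
p\Big(X_*\cdot y+\theta^{-2}s_*\sqrt{1-\theta^2|y|^2}\Big),\qquad|X_*|+|s_*|\gtrsim D_1 .
\]
If $|s_*|\gtrsim|X_*|$, its second derivative in $y_1$ has size $\gtrsim D_1$. Otherwise one of its first derivatives is monotone and has size $\gtrsim D_1$. Van der Corput's lemma gives a factor $D_1^{-1/2}$ for $\sigma=1$. Interpolation with $\sigma=0$ gives \eqref{orth}.

\subsection{The error terms}
Put $F_{i,+}=F_i$, $F_{i,-}=0$, and $\mathcal E_{i,\pm}=L_\pm w_{i,\pm}-i\phi\beta w_{i,\mp}-F_{i,\pm}$. Integrate the time derivative of $\sum_\pm\langle u_\pm,w_\pm\rangle_{L^2_x}$. Since $\phi\beta$ is self-adjoint, \eqref{w} gives
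\[
\Big|\sum_i(u_+,F_i)\Big|\lesssim\theta^{-CQ}\mathcal G+\sum_{i,\pm}|(u_\pm,\mathcal E_{i,\pm})| .
\]
It remains to bound the last sum by $Z^{-1}\mathcal X$. Fix $i$ and drop it from the notation. By \eqref{LI} and \eqref{model},
\begin{align*}
\mathcal E_\pm={}&\big[(\I-\J)\Xi H_\pm-i\phi\beta(\I-\J)1_{r\le r_\infty}A_\mp\big]\\
&-\J(1-\Xi)H_\pm-i\phi\beta\,\I(1_{r>r_\infty}A_\mp)=:\mathcal E^1+\mathcal E^2+\mathcal E^3 .
\end{align*}
Since $\chi=1$ on the Fourier supports of $u_\pm$ and $\phi u_\pm$, we may replace $\J$ by $\chi(-i\nabla)\J$ in $\mathcal E^1$. By \eqref{A}, there are functions $\mathsf a_\pm$ with
\[
\|A_\pm(t,r)\|_{\Sigma_i^{1/4}}\le\mathsf a_\pm(t\mp r),\qquad\|\mathsf a_\pm\|_{L^2(\R)}\lesssim Z .
\]

In $\mathcal E^1$ and $\mathcal E^2$, split $A$ and $H$ into dyadic pieces $r\approx R=\theta^{-2}S$, with $1\le S\lesssim s_\infty$. Each resulting term lives on a time interval of length $O(R)$, and is $O(R^C)$ in $\jb x^{-2}L^\infty_tL^2_x$. It is therefore $O(R^C)$ in $L^{4/3}_{t,x}$. By \eqref{X} with $M=R^{C+1}$, at the cost of an error $R^{-1}\mathcal X$ we may replace $u_\pm$ by a function $u'_\pm$ with
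\[
\|u'_\pm\|_{U^2}\lesssim R^{C\eta}\mathcal X=Z^{2C}S^{C\eta}\mathcal X .
\]

\subsubsection*{The parametrix error}
On a time interval of length $O(R)$, \eqref{bern} gives $\|\phi\|_{L^1L^\infty}\lesssim Z\theta^{-1/2}S^{1/2}$. By Lemma \ref{IJ}, \eqref{src} and the choice of $s_\infty$,
\[
|(u_\pm,\mathcal E^1)|\lesssim Z^C\Lambda_0^{10}\theta^{1/2}\sum_{S\lesssim s_\infty}\big(S^{-2/5}+m^2\theta^{-2}S^{8/5}\big)\mathcal X\lesssim Z^C\Lambda_0^{10}\theta^{1/3}\mathcal X .
\]

\subsubsection*{The truncation error}
The part of $\mathcal E^2$ coming from $f_i$ contributes $O(Z^C\theta\mathcal X)$, by \eqref{tail} and \eqref{src} with $\sigma=2/\eta$. For the other part, \eqref{tail} and \eqref{mult} bound the piece $r\approx R$ by
\[
\Big(\frac{D_1}{\Lambda(S)}\Big)^{1/4}\iint_{r\approx R,\ |t-t_i|\lesssim R}\Big(\sum_\nu\mathsf m_\nu\Big)\,\mathsf a_\mp(t\pm r)\,\|u'_\pm(t)\|_{L^2(\Omega\cap\{|x|=r\})}\,dtdr .
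\]
The first factor of the integrand has $L^2$ norm $O(R^\eta)$ on this region: use \eqref{bern} for $\nu\ge1/R$, and $\mathsf m_\nu\lesssim\nu$ otherwise. By \eqref{flux} and its time reflection, the product of the other two factors has $L^2$ norm $O(Z\|u'_\pm\|_{U^2})$. For small $\eta$ the sum over $S$ converges, and
\[
|(u_\pm,\mathcal E^2)|\lesssim Z^C\big((D_1/\Lambda_0)^{1/4}+\theta\big)\mathcal X .
\]

\subsubsection*{The far region}
By time reflection it suffices to treat $w^\infty=\I(1_{r>r_\infty}A_+)$, which is paired with $\phi\beta u_-$. Since $A_+$ is supported in $|X|\lesssim\Lambda(s_\infty)$, the definition of $\I$ gives
\[
|w^\infty(t,x)|\lesssim\theta^{-1}\Lambda(s_\infty)^{21}\int_{r>r_\infty}\K(r,x)\,\mathsf a_+(t-r)\,dr .
\]
By the Cauchy--Schwarz inequality in $r$, Lemma \ref{ker} and \eqref{flux},
\[
\big\||w^\infty||u_-|\big\|_2\lesssim\theta^{-1}\Lambda(s_\infty)^{21}k(r_\infty)\,Z\,m^{-\eta}\mathcal X .
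\]
Now $\|\phi\|_2\lesssim m^{-1-\eta}$ and $s_\infty\le m^{-6/5}$. Moreover
\[
\frac{k(r_\infty)}{\theta m}=\theta^{-1/10}m^{1/5}+m^{1/2}\lesssim m^{1/10}.
\]
Hence $|(u_\pm,\mathcal E^3)|\lesssim\Lambda_0^{21}m^{1/20}\mathcal X\le\Lambda_0^{21}\theta^{1/20}\mathcal X$.

Summing the three errors over $i$, we obtain
\[
\sum_{i,\pm}|(u_\pm,\mathcal E_{i,\pm})|\lesssim nZ^C\big((D_1/\Lambda_0)^{1/4}+\Lambda_0^{21}\theta^{1/20}\big)\mathcal X .
\]
Recall that $n$ and $D_1$ are bounded by fixed powers of $Z$. Choose $\Lambda_0$ to be a sufficiently large fixed power of $Z$, and then take $\eta$ small. The right side is then $O(Z^{-1}\mathcal X)$. This proves Proposition \ref{key}, and with it Theorem \ref{thm}.\qed

\begin{thebibliography}{99}
\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides}, Arch. Rational Mech. Anal. 127 (1994).
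\bibitem{BH} I. Bejenaru and S. Herr, \emph{On global well-posedness and scattering for the massive Dirac--Klein--Gordon system}, J. Eur. Math. Soc. 19 (2017).
\bibitem{C} T. Candy, \emph{Global existence for an $L^2$ critical nonlinear Dirac equation in one dimension}, Adv. Differential Equations 16 (2011).
\bibitem{CH} T. Candy and S. Herr, \emph{Transference of bilinear restriction estimates to quadratic variation norms and the Dirac--Klein--Gordon system}, Anal. PDE 11 (2018).
\bibitem{CHL} Y. Cho, S. Hong and K. Lee, \emph{Scattering and non-scattering of the Hartree-type nonlinear Dirac system at critical regularity}, arXiv:2106.01633.
\bibitem{CHL2} Y. Cho, S. Hong and K. Lee, \emph{Conditional large-data global well-posedness of Dirac equation with Hartree-type nonlinearity}, arXiv:2203.16938.
\bibitem{CHO} Y. Cho, S. Hong and T. Ozawa, \emph{Charge conjugation approach to scattering for the Hartree type Dirac equations with chirality}, arXiv:2207.12072.
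\bibitem{CL} Y. Cho and K. Lee, \emph{Small data scattering of Dirac equations with Yukawa type potentials in $L^2_x(\R^2)$}, arXiv:2107.11932.
\bibitem{D} V. Delgado, \emph{Global solutions of the Cauchy problem for the (classical) coupled Maxwell--Dirac and other nonlinear Dirac equations in one space dimension}, Proc. Amer. Math. Soc. 69 (1978).
\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009); erratum, 27 (2010).
\bibitem{Ho} S. Hong, \emph{Scattering of cubic Dirac equations with a general class of Hartree-type nonlinearity for the critical Sobolev data}, arXiv:2209.00231.
\bibitem{Hu} H. Huh, \emph{Global solutions to Gross--Neveu equation}, Lett. Math. Phys. 103 (2013).
\bibitem{LP} P. D. Lax and R. S. Phillips, \emph{Scattering Theory}, Academic Press, 1967.
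\bibitem{Ta} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).
\bibitem{Te} A. Tesfahun, \emph{Small data scattering for a cubic Dirac equation with Hartree type nonlinearity in $\R^{1+3}$}, arXiv:1710.07919.
\bibitem{W} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. 153 (2001).
\bibitem{Y} C. Yang, \emph{Scattering results for Dirac Hartree-type equations with small initial data}, arXiv:1710.11524.
\end{thebibliography}
\end{document}
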